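# Directed buy-at-bulk spanners and Steiner forests below $n^{2/3}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time $O(n^{9/14+\varepsilon})$-approximation for directed buy-at-bulk spanners with unit or polynomially bounded demands. Edge lengths may be arbitrary rationals, including negative ones, and all distance bounds are met exactly. The best previous ratio was $\tilde O(n^{4/5+\varepsilon})$, for polynomially bounded integer lengths. Since $9/14<2/3$, the result also improves the $O(n^{2/3+\varepsilon})$ ratio for the special case of Directed Steiner Forest with general edge costs.

## 1. Introduction

An instance of **Buy-at-Bulk Spanner** [10] consists of a simple digraph $G=(V,E)$ on $n$ vertices and $k\le n^2$ terminal pairs.

- Each edge has an upfront cost $\sigma(e)\ge0$, a pay-per-use cost $\delta(e)\ge0$, and a length $\ell(e)$. No cycle has negative length.
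- Each pair $p=(s_p,t_p)$ has a positive integer demand $d_p$ and a distance bound $D_p$.

We must choose $s_p$–$t_p$ paths $P_p$ with $\ell(P_p)\le D_p$ that minimize
$$\sigma\Big(\bigcup_p P_p\Big)+\sum_p d_p\,\delta(P_p).$$
All numbers are rationals written in binary, and the instance is assumed feasible. The case $\delta=0$ is the pairwise weighted spanner problem. Dropping the distance bounds gives directed buy-at-bulk network design. Doing both gives Directed Steiner Forest (DSF).

### Previous results

The best ratios known in terms of $n$ were the following.

| Problem | Ratio | Source |
|---|---|---|
| Buy-at-bulk spanner, unit demands, polynomially bounded integer lengths | $\tilde O(n^{4/5+\varepsilon})$ | Grigorescu, Kumar, Lin [10] |
| Pairwise weighted spanner, polynomially bounded integer lengths | $\tilde O(n^{4/5+\varepsilon})$ | Grigorescu, Kumar, Lin [9] |
| Directed buy-at-bulk, unit demands | $O(n^{4/5+\varepsilon})$ | Antonakopoulos [2] |
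| DSF | $O(n^{2/3+\varepsilon})$ | Berman, Bhattacharyya, Makarychev, Raskhodnikova, Yaroslavtsev [3] |

Papers from September and November 2026 still report the DSF bound as the best known [12, 14].

In terms of $k$, the ratio $O(k^{1/2+\varepsilon})$ for DSF is due to Chekuri, Even, Gupta and Segev [4]. It is extended to buy-at-bulk spanners in [10]. For general rational lengths, that extension slightly violates the distance bounds and needs well-conditioned input.

Smaller exponents are known when all edges have unit cost: $4/7$ for DSF [1], and $3/5$ for pairwise spanners with unit lengths [5]. We do not improve those two special cases.

### New result

**Theorem 1.** For every fixed $\varepsilon>0$, there is a randomized polynomial-time algorithm for Buy-at-Bulk Spanner that meets every distance bound exactly and, with high probability, has approximation ratio
$$O\Big(\min\{n^{9/14+\varepsilon},\,k^{1/2+\varepsilon}\}\cdot\log\frac{2d_{\max}}{d_{\min}}\Big).$$

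Every row of the table thus improves to $O(n^{9/14+\varepsilon})$, and the restrictions on lengths disappear.

### Outline

Let $\alpha$ be the target ratio. The framework of Feldman, Kortsarz and Nutov [7] and Berman et al. [3] combines junction trees, random hubs and randomized rounding. It succeeds when $\rho=n^2/\alpha^3$ is at most $1$. We add two ingredients for larger $\rho$.

First, if hubs and rounding fail, then what remains of a typical optimal path is highly constrained. For each $c\le4$, all $c$-tuples of its vertices lie in a computable list of size $\tilde O(\alpha\rho^{c+1})$ (Section 4).

Second, these lists let us explore the optimum from one guessed edge (Section 5). If the optimal paths through that edge have a cheap union, they give a good junction tree. Otherwise their union meets many other optimal paths, and the lists confine those paths to small vertex sets. This loses a factor of about $\rho^9$. Solving $\rho^9=\alpha$ gives $\alpha=n^{9/14}$.

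## 2. Preliminaries

Assume $n\ge3$. Hidden constants may depend on $\varepsilon$, and $\tilde O$ hides powers of $\log n$. Clear denominators so that lengths and distance bounds are integers. Until the end of Section 6, all demands are $1$.

### Requests and witnesses

A *request* $p$ is a pair of label functions $a_p,b_p:V\to\mathbb Z\cup\{+\infty\}$. A walk $P$ from $u$ to $v$, possibly with no edges, *serves* $p$ if
$$a_p(u)+\ell(P)+b_p(v)\le0.$$
A terminal pair is the request with $a_p(s_p)=0$, $b_p(t_p)=-D_p$, and all other labels infinite.

A *routing* of a set $Q$ of requests assigns a serving walk $P_p$ to each $p\in Q$. Its cost is $\sigma(\bigcup P_p)+\sum\delta(P_p)$, and its *density* is its cost divided by $|Q|$. Deleting a cycle increases neither length nor cost, so walks can always be made simple. "Path" means simple path.

Fix a number $\tau>0$, our estimate of the optimum, and put $B=8\tau/k$. A *witness* is a routing by paths that has cost at most $\tau$ and satisfies $\delta(P_p)\le B$ for each path. It is an *$L$-witness* if also $\sigma(P_p)\le L$ for each path. Its *size* is the number of requests it serves. Witnesses are used only in the analysis.

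### Algorithmic conventions

To *guess* an object is to try every member of a computed list of polynomial size. Guesses are nested to constant depth.

Our procedures output polynomially many candidate routings, all valid whatever the guesses. "We can find" means that, with high probability, some candidate has the stated property. Repetition makes failure probabilities exponentially small.

We use the following consequence of Markov's inequality twice. Suppose a random routing serves $\Omega(q)$ out of $q$ given requests in expectation and has expected cost at most $C$. Then with constant probability it serves $\Omega(q)$ of them at cost $O(C)$.

### Connectors

We round costs and leave lengths exact, as in [11]. Given $L>0$, define
$$\omega(e)=1+\big\lfloor n\big(\sigma(e)/L+\delta(e)/B\big)\big\rfloor .$$
For $j\in\{1,2,3\}$, the *$j$-connector* from $u$ to $v$ is a fixed shortest $u$–$v$ walk among those of $\omega$-weight at most $3nj$. Let $\Delta_j(u,v)$ be its length, or $+\infty$ if there is none. Dynamic programming over the weight computes all connectors in polynomial time. Directly from the definition:

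- A $j$-connector has $\sigma\le3jL$ and $\delta\le3jB$.
- A $u$–$v$ path with $\sigma\le L$ and $\delta\le B$ has length at least $\Delta_1(u,v)$.
- $\Delta_{i+j}(u,w)\le\Delta_i(u,v)+\Delta_j(v,w)$ for $i+j\le3$.

### Junctions

We need a version of the junction-tree algorithms of [4, 5, 10] that handles requests and arbitrary lengths. It is proved in Section 7.

**Lemma 2.** Suppose $q\ge1$ requests are served by paths $P_p$ that share a vertex and satisfy $\delta(P_p)\le B$. Then we can find a routing of density
$$O(k^\varepsilon\log 2k)\cdot\Big(\sigma\big(\textstyle\bigcup P_p\big)/q+B\Big).$$

## 3. A sampling lemma

### Samples and trimming

A *sample* is a family $F=(F_p)$ of edge sets, one per request. Its cost is $\sigma(\bigcup F_p)+\sum\delta(F_p)$. It defines *advanced labels*
$$a'_p(v)=\min_u\big(a_p(u)+\operatorname{dist}_{F_p}(u,v)\big),\qquad b'_p(v)=\min_u\big(\operatorname{dist}_{F_p}(v,u)+b_p(u)\big),$$
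where distances refer to $\ell$. A routing for the advanced labels extends to one for the old labels by adding two paths in $F_p$ for each routed request. The extra cost is at most twice the cost of $F$. We omit the subscript $p$ when it is clear.

An edge $(u,v)$ is *forward tense* if $a'(u)+\ell(u,v)<a'(v)$. It is *backward tense* if $\ell(u,v)+b'(v)<b'(u)$. No edge of $F_p$ is tense for $p$.

A path serving $(a,b)$ also serves $(a',b')$. To *trim* it, take a minimal subpath that serves $(a',b')$. If the trimmed path has an edge, then **its first edge is forward tense and its last edge is backward tense**. Otherwise that edge could be dropped.

### Windows

A *potential* is a function $\varphi:V\to\mathbb Z\cup\{+\infty\}$. A potential and a threshold $x\in\mathbb Z\cup\{+\infty\}$ specify a *forward window* and its *boundary*:
$$W=\{u:a'(u)+\varphi(u)\le x\},$$
$$\partial W=\{(u,v)\text{ forward tense}:\ u\in W,\ \ a'(u)+\ell(u,v)+\varphi(v)\le x\}.$$
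Throughout, being at most a threshold includes being finite. Thus $x=+\infty$ acts as a sufficiently large integer.

*Backward windows* are defined by reversing all edges and exchanging $a'$ and $b'$. Windows with different parameters count as different, even if their vertex sets coincide.

Fix, before sampling, at most $2n$ potentials for each request and each direction. A *selection rule* is a polynomial-time algorithm that, given $F$, outputs for every request $p$ a list $\mathcal W_p$ of windows with these potentials. Repetitions are allowed, and thresholds may depend on $F$. Put $\kappa=32\lceil\ln n\rceil$.

**Lemma 3.** Given a selection rule and a rational $\beta>0$, we can compute in expected polynomial time polynomially many samples, each of cost at most $4\beta\tau$, with the following property. For every witness $(P_p)_{p\in Q}$, one of the samples satisfies
$$\sum_{p\in Q}\sum_{W\in\mathcal W_p}|\partial W\cap P_p|\ \le\ \frac\kappa\beta\sum_p\sum_{W\in\mathcal W_p}|W|. \tag{1}$$

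*Proof.* Consider the polytope
$$K=\Big\{f\in[0,1]^{[k]\times E}:\ \sum_e\sigma(e)\max_p f_{p,e}+\sum_{p,e}\delta(e)f_{p,e}\le\tau\Big\}.$$
It contains the incidence vector $f^*$ of every witness.

**Sampling from a point $f\in K$.** Draw independent uniform $\xi_e\in[0,1]$ and set $F_p=\{e:\xi_e<\beta f_{p,e}\}$. The expected cost is at most $\beta\tau$, so the cost is at most $4\beta\tau$ with probability at least $3/4$.

We claim that, with probability at least $3/4$, every window $W$ of every request $p$ satisfies
$$\sum_{e\in\partial W}f_{p,e}\le\frac{16|W|\ln n}{\beta}. \tag{2}$$
We count the possible boundaries, in the spirit of [3, 6]. Empty windows have empty boundaries. So fix a request, a direction (say forward), a potential $\varphi$, and a vertex set $W$ of size $s\ge1$. Write $t_u=a'(u)$ for $u\in W$, and take the threshold $x$ finite.

An edge $(u,v)$ with $u\in W$ belongs to $\partial W$ exactly when
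$$t_u+\ell(u,v)+\varphi(v)\le x\quad\text{and}\quad\big(v\notin W\ \text{ or }\ t_u+\ell(u,v)<t_v\big).$$
Indeed, for $v\notin W$ the first inequality already implies that the edge is tense.

Hence $\partial W$ is determined by the signs of at most $2n^2$ fixed affine functions of the $s+1$ variables $(t,x)$. By the standard bound for hyperplane arrangements, $N$ affine functions of $d$ real variables have at most $\sum_{i\le d}2^i\binom Ni\le(2N+1)^d$ sign patterns. So there are at most $(4n^2+1)^{s+1}\le n^{8s}$ possible boundaries.

An actual boundary consists of tense edges and is therefore disjoint from $F_p$. A fixed edge set violating (2) is disjoint from $F_p$ with probability at most $n^{-16s}$. The total failure probability is at most
$$4nk\sum_{s\ge1}n^s\,n^{8s}\,n^{-16s}\le8n^{-4}<1/4,$$
which proves the claim.

Let $w_{p,e}$ count the windows in $\mathcal W_p$ whose boundary contains $e$. Resample until $F$ has cost at most $4\beta\tau$ and
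$$\langle w,f\rangle\le\frac{\kappa}{2\beta}\sum_p\sum_{W\in\mathcal W_p}|W|. \tag{3}$$
Both conditions can be checked, and each trial succeeds with probability at least $1/2$.

**Choosing the points.** We use follow-the-regularized-leader. For $t=1,\dots,T$, let $f^t$ maximize $\eta\sum_{i<t}\langle w^i,f\rangle-\frac12\|f\|_2^2$ over $K$. Obtain $F^t$ and $w^t$ from $f^t$ as above. Each maximization is a convex quadratic program of polynomial size and is solvable exactly in polynomial time [13].

The standard regret bound [15, Theorem 2.11] says that if $\|w^t\|_2^2\le A$ for all $t$, then every $f^*\in K$ satisfies
$$\sum_{t=1}^T\langle w^t,f^*-f^t\rangle\le\frac{\|f^*\|_2^2}{2\eta}+\eta TA.$$
Here $A$ is polynomially bounded and $\|f^*\|_2^2\le kn^2$. With $\eta=1/(4A)$ and $T=8Akn^2$, the right side is at most $T/2$. So some $t$ has $\langle w^t,f^*\rangle\le\langle w^t,f^t\rangle+1/2$.

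For a witness, $\langle w^t,f^*\rangle$ is a nonnegative integer. It follows that $\langle w^t,f^*\rangle\le2\langle w^t,f^t\rangle$. Now (3) gives (1). ∎

**Corollary 4.** Let sets $Y_p\subseteq V$ be given. Suppose some witness of size $q\ge1$ has $V(P_p)\subseteq Y_p$ for all its paths. Then we can find a routing of at least $q/2$ requests with cost $O\big(\tau\log n\cdot\sum_p|Y_p|/q\big)$.

*Proof.* Guess $q$. For each request select one forward window, with threshold $+\infty$ and potential equal to $0$ on $Y_p$ and $+\infty$ elsewhere. Its size is at most $|Y_p|$. Apply Lemma 3 with $\beta=2\kappa\sum_p|Y_p|/q$.

If a trimmed witness path has an edge, its first edge lies in the selected boundary. By (1), this happens for at most $q/2$ requests. Each other witness request is served within $F_p$, and a shortest-path computation finds its route. ∎

## 4. Short lists for witness paths

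**Lemma 5.** Let $\gamma>0$ be a constant, let $\alpha,\rho\ge1$ be polynomially bounded, and put $m=\alpha\rho$. Suppose there is an $L$-witness of size at least $\gamma k$. We can guess a sample of cost at most $4\alpha\tau$ and compute lists
$$T_p^c\subseteq V^c,\qquad |T_p^c|=\tilde O(m\rho^c)\qquad(1\le c\le4),$$
such that one of the following holds for the advanced labels.

1. We can find a routing of $\Omega(k)$ requests with cost $\tilde O(n^2L/m+\tau)$.
2. Some $L$-witness of size at least $\gamma k/4$ satisfies $V(P_p)^c\subseteq T_p^c$ for all its paths and all $c\le4$.

*Proof.* For $j\in\{2,3\}$, let $W_j^+(v,x)$ be the forward window with potential $\Delta_j(\cdot,v)$ and threshold $x$. Let $W_j^-(v,x)$ be the backward window with potential $\Delta_j(v,\cdot)$ and threshold $x$. These potentials do not depend on the sample.

Given a sample and a request, define
$$r(v)=\max_{x\in\mathbb Z}\min\big\{|W_2^+(v,x)|,\ |W_2^-(v,-x)|\big\},\qquad U=\{v:r(v)\ge1\},$$
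$$Z=\{(u,v):a'(u)+\Delta_3(u,v)+b'(v)\le0\},$$
$$\theta^\pm(v,s)=\sup\{x\in\mathbb Z:|W_2^\pm(v,x)|\le s\}.$$
All of these are computable in polynomial time, by sorting the values that define the windows. Call the request *rich* if $|Z|>m$ or $\sum_v r(v)>m$, and *poor* otherwise. A poor request has $|U|\le m$.

**Step 1: serving rich requests.** Buy each 3-connector independently with probability $1/m$. This serves any request with $|Z|>m$ with probability at least $1-1/e$.

Next let $\Lambda=1+\lfloor\log_2n\rfloor$. For each $j=0,\dots,\Lambda-1$, make each vertex a hub independently with probability $\min\{1,2^j\Lambda/m\}$. For each hub, buy each 2-connector into it and each 2-connector out of it independently with probability $2^{-j}$.

Suppose $\sum_v r(v)>m$. Since $r(v)\le\sum_{j:2^j\le r(v)}2^j$, there is a $j$ for which more than $m/(2^j\Lambda)$ vertices have $r(v)\ge2^j$. With probability at least $1-1/e$, one such vertex $v$ becomes a hub for this $j$.

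Let $x$ attain $r(v)$. With probability at least $(1-1/e)^2$, we then buy a connector from $W_2^+(v,x)$ to $v$ and a connector from $v$ to $W_2^-(v,-x)$. Their concatenation serves the request.

The expected number of connectors bought is $O(n^2\Lambda^2/m)$. Each has $\sigma=O(L)$, and each route has $\delta=O(B)$. So we can serve a constant fraction of the rich requests at cost $\tilde O(n^2L/m+\tau)$.

**Step 2: the selection rule.** Put $R=\lceil20\kappa\rho/\gamma\rceil=\tilde O(\rho)$. Select no windows for rich requests. For a poor request select:

- **Type I:** $W_2^+(v,\theta^+(v,r(v)))$ and $W_2^-(v,\theta^-(v,r(v)))$ for $v\in U$, each $R$ times.
- **Type II:** $W_3^+(v,-b'(v))$ when $b'(v)<\infty$, and $W_3^-(v,-a'(v))$ when $a'(v)<\infty$, each $R$ times.
- **Type III:** $W_2^+(v,\theta^+(v,R))$ for $v\in U$, once each.

Without repetitions, the three types have total sizes at most $2\sum_v r(v)\le2m$, $2|Z|\le2m$, and $|U|R\le mR$. With repetitions, the total is at most $5mR$.

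Apply Lemma 3 with $\beta=\alpha$, and guess a sample satisfying (1) for the given witness. The right side of (1) is at most $5\kappa\rho Rk\le\gamma kR^2/4$. So all but at most $\gamma k/4$ witness requests satisfy
$$\sum_{W\in\mathcal W_p}|\partial W\cap P_p|\le R^2. \tag{4}$$

Trim the witness paths. If at least $\gamma k/4$ requests are rich, Step 1 gives outcome 1. If at least $\gamma k/4$ trimmed paths are single vertices, outcome 1 holds at zero cost.

Otherwise, at least $\gamma k/4$ witness requests are poor, satisfy (4), and have a trimmed path with an edge. We show that their trimmed paths give outcome 2.

**Step 3: small neighborhoods.** For a nested family of sets $X(x)$ indexed by $x\in\mathbb Z$, let $[X(x)]_s$ be the union of its members of size at most $s$. This set has size at most $s$. For a poor request and $v\in V$, define
$$\begin{aligned}
N_1(v)&=[W_2^+(v,x)]_R,\\
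N_2(v)&=[W_2^-(v,x)]_R,\\
N_3(v)&=\big[\{u\in U:x+\Delta_1(v,u)\le\theta^+(u,r(u))\}\big]_R,\\
N_4(v)&=\big[\{u\in U:x+\Delta_1(u,v)\le\theta^-(u,r(u))\}\big]_R,\\
M(v)&=\big[\{u\in U:x+\Delta_1(v,u)\le\theta^+(u,R)\}\big]_{R^2}.
\end{aligned}$$
Let $N(v)=N_1(v)\cup\dots\cup N_4(v)$. These sets are computable by sorting, with $|N(v)|\le4R$ and $|M(v)|\le R^2$.

Fix one of the requests retained in Step 2, with trimmed path $z_0,\dots,z_h$.

**Claim.** For $1\le i\le j\le h-1$:

- (a) $z_i\in U$ and $z_0,z_h\in N(z_i)$;
- (b) $z_j\in M(z_i)$;
- (c) $z_i,\dots,z_j\in N(z_i)\cup N(z_j)$.

To prove this, let $e^+=(z_0,z_1)$ and $e^-=(z_{h-1},z_h)$, and put
$$x_i=a'(z_0)+\ell(z_0,\dots,z_i),\qquad y_i=\ell(z_i,\dots,z_h)+b'(z_h).$$
Then $x_i+y_i\le0$. For $1\le i\le h-1$, $s\in\{1,2\}$, any vertex $u$, and any threshold $x$,
$$x_i+\Delta_s(z_i,u)\le x\ \Longrightarrow\ e^+\in\partial W_{s+1}^+(u,x), \tag{5}$$
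$$y_i+\Delta_s(u,z_i)\le x\ \Longrightarrow\ e^-\in\partial W_{s+1}^-(u,x). \tag{6}$$
For (5), every subpath has $\sigma\le L$ and $\delta\le B$. So both $x_0+\Delta_{s+1}(z_0,u)$ and $x_1+\Delta_{s+1}(z_1,u)$ are at most $x_i+\Delta_s(z_i,u)$. Since $e^+$ is forward tense, it lies in the boundary. The proof of (6) is symmetric.

By (4), each of $e^+$ and $e^-$ lies in the boundaries of at most $R$ different windows of Types I and II, and of at most $R^2$ windows of Type III.

*Proof of (a).* We have $z_0\in W_2^+(z_i,x_i)$ and $z_h\in W_2^-(z_i,y_i)\subseteq W_2^-(z_i,-x_i)$. Hence $z_i\in U$.

If $u\in W_2^+(z_i,x_i)$, then $y_i+\Delta_2(u,z_i)\le-a'(u)$. By (6), $e^-$ lies in the boundary of the Type II window $W_3^-(u,-a'(u))$. Therefore
$$|W_2^+(z_i,x_i)|\le R, \tag{7}$$
and so $z_0\in N_1(z_i)$. Symmetrically, $z_h\in N_2(z_i)$.

*Proof of (b).* Consider the member with $x=x_i$ of the family defining $M(z_i)$. By (5), each of its vertices gives a Type III boundary containing $e^+$. So it has size at most $R^2$. It contains $z_j$, because (7) for the index $j$ gives
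$$x_i+\Delta_1(z_i,z_j)\le x_j\le\theta^+(z_j,R).$$

*Proof of (c).* By (5) and the Type I windows, the member with $x=x_i$ of the family defining $N_3(z_i)$ has size at most $R$. By (6), so does the member with $x=y_j$ of the family defining $N_4(z_j)$.

Let $i\le t\le j$. Since $y_t\le-x_t$, at least one of $W_2^+(z_t,x_t)$ and $W_2^-(z_t,y_t)$ has size at most $r(z_t)$. In the first case,
$$x_i+\Delta_1(z_i,z_t)\le x_t\le\theta^+(z_t,r(z_t)),$$
so $z_t\in N_3(z_i)$. In the second case, symmetrically, $z_t\in N_4(z_j)$. This proves the Claim.

**Step 4: the lists.** Rich requests get empty lists. For a poor request, let $T_p^c$ consist of the $c$-tuples of the following three kinds.

- Two different coordinates hold some $v\in U$ and $v'\in M(v)$, and all others lie in $N(v)\cup N(v')$.
- One coordinate holds some $v\in U$, and all others lie in $N(v)$.
- All coordinates lie in $\{u,v\}$ for some $(u,v)\in Z$.

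There are $O(mR^c)$, $O(mR^{c-1})$ and $O(m)$ such tuples, respectively.

Take any $c$-tuple of vertices of the trimmed path. If at least two coordinates hold interior vertices, choose two that hold the earliest and the latest of these. By the Claim, the tuple is of the first kind. If exactly one coordinate holds an interior vertex, the tuple is of the second kind by (a). If none does, it is of the third kind, because $(z_0,z_h)\in Z$. ∎

## 5. Exploring a witness from one edge

**Lemma 6.** Let $\gamma>0$ be a constant, $\alpha\ge1$, and $\psi>0$. Suppose each request has lists $A_p\subseteq E\times E$ and $C_p\subseteq E\times V$ such that every edge $e$ with $\sigma(e)>0$ satisfies
$$\#\{(p,e'):(e,e')\in A_p\}\le\mu_1\frac{k\,\sigma(e)}\tau,\qquad \#\{(p,v):(e,v)\in C_p\}\le\mu_2\frac{k\,\sigma(e)}\tau. \tag{8}$$
Suppose also that some witness of size at least $\gamma k$ satisfies, for all its paths,
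$$\sigma(P_p)\ge\psi\tau/\alpha,\qquad E(P_p)\times E(P_p)\subseteq A_p,\qquad E(P_p)\times V(P_p)\subseteq C_p.$$
Then we can find a routing of at least $\gamma k/2$ requests with cost $\tilde O\big((k^\varepsilon\alpha+\mu_1\mu_2/\psi^2)\,\tau\big)$.

*Proof.* We use the following observation twice.

**Pruning.** Any family of $q$ paths whose union has $\sigma$-cost at most $\tau$ has a subfamily of at least $q/2$ paths with this property: every set $S$ of edges used by the subfamily meets at least $q\sigma(S)/(2\tau)$ of its paths.

To see this, repeatedly take a violating set $S$ and delete the paths meeting it. The sets taken are pairwise disjoint, so at most $q/2$ paths are deleted.

Now suppose fewer than $\gamma k/2$ requests have been served so far. We find a routing of unserved requests with density
$$\tilde O\big((k^\varepsilon\alpha+\mu_1\mu_2/\psi^2)\,\tau/k\big). \tag{9}$$
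Repeatedly taking the candidate of least density then proves the lemma.

There are $q\ge\gamma k/2$ unserved witness requests. Prune their paths to get a family $\mathcal P_0$. The sum of $\sigma(P)$ over $\mathcal P_0$ is at least $q\psi\tau/(2\alpha)$, while its union costs at most $\tau$. So some edge $e_0$ with $\sigma(e_0)>0$ lies on $\lambda$ paths of $\mathcal P_0$, where
$$\lambda\ge\frac{q\psi}{2\alpha}\qquad\text{and}\qquad\lambda\ge\frac{q\,\sigma(e_0)}{2\tau}. \tag{10}$$
The first inequality comes from averaging and the second from pruning.

Prune these $\lambda$ paths to get $\mathcal P_1$. Let $S$ be the set of edges of positive $\sigma$-cost used by $\mathcal P_1$.

**Case 1: $\sigma(S)\le\psi\tau$.** The paths of $\mathcal P_1$ share a vertex, and $\sigma(S)/|\mathcal P_1|\le2\psi\tau/\lambda\le4\alpha\tau/q$. Lemma 2 gives (9).

**Case 2: $\sigma(S)>\psi\tau$.** Guess $e_0$ and $\lambda$, and compute
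$$\widehat S=\Big\{e:\ \sigma(e)>0,\ \ \#\{p:(e_0,e)\in A_p\}\ge\frac{\lambda\,\sigma(e)}{2\tau}\Big\}.$$
Each $e\in S$ lies on at least $\lambda\sigma(e)/(2\tau)$ paths of $\mathcal P_1$, all of which contain $e_0$. Hence $S\subseteq\widehat S$. By (8) and (10),
$$\sigma(\widehat S)\le\frac{2\tau}{\lambda}\cdot\mu_1\frac{k\,\sigma(e_0)}{\tau}\le\frac{4\mu_1k\tau}{q}=O(\mu_1\tau).$$

Define $Y_p=\{v:(e,v)\in C_p\text{ for some }e\in\widehat S\}$. By (8) again,
$$\sum_p|Y_p|\le\mu_2\,k\,\sigma(\widehat S)/\tau=O(\mu_1\mu_2k).$$

By the pruning of $\mathcal P_0$, the number $q'$ of its paths that meet $S$ is at least $\psi q/2$. Each such path $P_p$ lies entirely in $Y_p$. Corollary 4, applied to the unserved requests, gives density
$$O\Big(\tau\log n\cdot\sum_p|Y_p|\big/q'^2\Big)=\tilde O\Big(\frac{\mu_1\mu_2\,\tau}{\psi^2k}\Big).$$
This proves (9). ∎

## 6. Proof of Theorem 1

Set
$$\rho_0=\lceil n^{1/14}\rceil,\qquad\alpha=\rho_0^9,\qquad\Gamma=\lceil n^\varepsilon\rceil,\qquad L_\rho=\frac{8\rho\,\tau}{\rho_0\,\alpha}\quad(1\le\rho\le\rho_0).$$
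Since $n^2\le\rho_0^{28}=\alpha^3\rho_0$, we have
$$\frac{n^2L_\rho}{\alpha\rho}\le8\alpha\tau. \tag{11}$$

**Lemma 7.** Let $\gamma>0$ be a constant and $1\le\rho\le\rho_0$. If there is an $L_\rho$-witness of size at least $\gamma k$, then we can find a routing of $\Omega(k)$ requests with cost $\tilde O(n^{2\varepsilon}\alpha\tau)$.

*Proof.* Apply Lemma 5 and pass to the advanced labels, at an extra cost of $O(\alpha\tau)$. Outcome 1 finishes the proof by (11), so assume outcome 2.

If $\rho=1$, apply Corollary 4 with $Y_p=T_p^1$. These sets have size $\tilde O(\alpha)$, so we serve $\Omega(k)$ requests at cost $\tilde O(\alpha\tau)$.

If $\rho>1$, view each edge as a pair of vertices. Then $T_p^4$ gives a list $A_p\subseteq E\times E$, and $T_p^3$ gives a list $C_p\subseteq E\times V$. Their sizes are at most $\alpha\mu_1$ and $\alpha\mu_2$ respectively, where
$$\mu_1=\tilde O(\rho^5),\qquad\mu_2=\tilde O(\rho^4).$$

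Buy every edge that violates one of the inequalities (8), and reset its upfront cost to zero. The edges violating the first inequality have total cost at most $\frac{\tau}{\mu_1k}\sum_p|A_p|\le\alpha\tau$. The same holds for the second. Now (8) holds for all edges of positive cost.

Under the new costs, one of the following applies to the witness from outcome 2.

- **At least $\gamma k/8$ paths have $\sigma(P_p)>L_\rho/\Gamma$.** Apply Lemma 6 with $\gamma/8$ and $\psi=\rho/(\rho_0\Gamma)$. We have $k^\varepsilon\le n^{2\varepsilon}$ and
$$\mu_1\mu_2/\psi^2=\tilde O(\rho^7\rho_0^2\,\Gamma^2)\le\tilde O(n^{2\varepsilon}\alpha),$$
so the cost is as required.
- **At least $\gamma k/8$ paths have $\sigma(P_p)\le L_\rho/\Gamma$.** These form an $L_{\rho'}$-witness for $\rho'=\max\{1,\rho/\Gamma\}$. Recurse with the new labels and costs, using $\rho'$ and $\gamma/8$ and keeping $k,\tau,B$ unchanged.

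The algorithm tries all alternatives. The recursion reaches $\rho=1$ within $\lceil1/\varepsilon\rceil$ steps. Hence $\gamma$ remains a constant, the running time is polynomial, and the purchases along any branch total $O(\alpha\tau)$. ∎

### Finding a routing of low density

Suppose all $k$ requests have a routing by paths of cost at most $\tau$. At most $k/8$ of these paths have $\delta>B$. Discard them.

If some vertex lies on at least $k/\alpha$ remaining paths, Lemma 2 gives density
$$\tilde O(n^{2\varepsilon}\alpha\tau/k). \tag{12}$$
Otherwise each edge lies on fewer than $k/\alpha$ of them, so $\sum\sigma(P_p)\le k\tau/\alpha$. At most $k/8$ of them then have $\sigma(P_p)>8\tau/\alpha=L_{\rho_0}$. This leaves an $L_{\rho_0}$-witness of size at least $3k/4$, and Lemma 7 again gives (12).

For the bound in terms of $k$, we argue as in [4]. Either some vertex lies on at least $\sqrt k$ of the paths with $\delta\le B$, or one of those paths has $\sigma(P_p)=O(\tau/\sqrt k)$. Apply Lemma 2 to that family or to that single path. This gives density
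$$O\big(k^{1/2+\varepsilon}\log(2k)\cdot\tau/k\big). \tag{13}$$

### Unit demands

Shortest-path computations on the edges with $\sigma=\delta=0$ detect and solve the case $\mathrm{OPT}=0$. Otherwise, guess a power of two $\tau\in[\mathrm{OPT},2\,\mathrm{OPT}]$. There are polynomially many choices.

Repeatedly take the candidate routing of least density for the unserved terminal pairs, with $k$ equal to their current number. Always include a shortest path for one pair among the candidates, so that the process ends with a feasible solution in every case.

The unserved pairs always have a routing of cost at most $\tau$, so (12) and (13) apply in every round. Summing over rounds loses a harmonic factor $O(\log2k)$. Since $\alpha=O(n^{9/14})$, rescaling $\varepsilon$ gives the ratio $O(\min\{n^{9/14+\varepsilon},k^{1/2+\varepsilon}\})$. Lengths were never rounded, so all distance bounds hold exactly.

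### General demands

Group the pairs by $d_p\in[2^i,2^{i+1})$. Solve each group as a unit-demand instance with pay-per-use costs $2^{i+1}\delta$. Its optimum is at most $2\,\mathrm{OPT}$, and its objective bounds the true cost from above. There are $O(\log(2d_{\max}/d_{\min}))$ groups. This proves Theorem 1, given Lemma 2. ∎

## 7. Proof of Lemma 2

Let $o$ be the common vertex, which we guess. Put $H=\lceil2/\varepsilon\rceil$, $g=\lceil k^{1/H}\rceil$, and $C=\sigma(\bigcup P_p)$.

Steps 1 and 2 show that a cheap structured solution exists. We describe them for the prefixes ending at $o$; the suffixes are symmetric. Step 3 is the algorithm.

**Step 1: arranging the prefixes in a tree.** A shortest-path tree could have large pay-per-use costs. Instead we use random levels, in the manner of Thorup and Zwick [16].

Give each prefix an independent level in $\{0,\dots,H\}$ with $\Pr[\text{level}\ge i]=g^{-i}$. At each vertex $z\ne o$, order the prefixes through $z$ by increasing remaining length to $o$, breaking ties in a fixed way.

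Create a node $(p,z)$ for each vertex $z$ of each prefix, and merge the nodes $(p,o)$ into one root. If a prefix $p'$ of higher level precedes $p$ at $z$, link $(p,z)$ to one such $(p',z)$ at zero cost and length. Otherwise link $(p,z)$ to the next node of its own prefix by a copy of the corresponding edge.

Each link raises the level or advances along a prefix, so the links form a tree. Switching prefixes never increases the remaining length and happens at most $H$ times. Thus the tree walk from the start of each prefix is no longer than that prefix and has $\delta\le B':=(H+1)B$.

Fix $z$. For $i<H$, the expected number of level-$i$ prefixes with no higher-level predecessor at $z$ is at most
$$\sum_{j\ge0}g^{-i}(1-g^{-i-1})^j=g.$$
The expected number of level-$H$ prefixes is at most $1$. So each edge has at most $Hg+1$ copies in expectation, and some choice of levels gives a tree of $\sigma$-cost $O(gC)$.

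**Step 2: reducing the height** (cf. Zelikovsky [17]). Attach a leaf at zero cost and length to each of the $q$ starting nodes, and list these leaves in depth-first order. For $0\le i\le H$, split the list into consecutive blocks of $g^{H-i}$ leaves, the last possibly shorter.

Represent each block by the least common ancestor of its leaves. Join it to the representative of its parent block by the tree walk between them, and join the top block to the root. This gives a tree of height $H+1$ with $O(q)$ links, in which the leaf-to-root walks are unchanged.

An old link is used to join a child block to its parent only if the parent has leaves both below and not below that link. The leaves below a link form an interval, so at most two blocks per level have this property. Each has at most $g$ children. Every old link is therefore used at most $2gH+1$ times, and the new tree has $\sigma$-cost $O(g^2C)$.

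Let $\mathcal C$ be the set of all 1-connectors formed with $B'$ in place of $B$ and with $L\in\{B,2B,4B,\dots\}$, up to the first value that is at least $\sigma(E)$. This set has polynomial size.

Shorten each new link $X$ to a path, and replace it by the connector with the least sufficient $L$. The replacement is no longer than $X$ and has $\sigma\le6\sigma(X)+3B$ and $\delta\le3B'$.

We now have an in-tree and an out-tree of connectors, both of height at most $H+1$. Together they serve the $q$ requests and have $\sigma$-cost $C'=O(g^2C+qB)$.

**Step 3: finding comparable trees.** Let $\mathcal T^{\rm in}$ be the tree of all sequences of at most $H+1$ connectors from $\mathcal C$ that form a walk ending at $o$. A child extends its parent by one connector, and the cost $c_\nu$ of a node $\nu$ is the $\sigma$-cost of that connector. The root has cost zero. Define $\mathcal T^{\rm out}$ symmetrically. Both trees have polynomial size.

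For a request $p$, an in-node whose walk $X$ starts at $u$ has *value* $a_p(u)+\ell(X)$. An out-node whose walk $X$ ends at $v$ has value $\ell(X)+b_p(v)$.

Introduce a variable $y_{p,\nu,\nu'}\ge0$ for each in-node $\nu$ and out-node $\nu'$ whose values sum to at most $0$. For a node $\zeta$ of either tree, let $y_p(\zeta)$ be the sum of the variables of $p$ for which $\nu$ or $\nu'$ lies in the subtree of $\zeta$. Solve the linear program
$$\min\sum_\zeta c_\zeta x_\zeta\qquad\text{subject to}\qquad\sum_{p,\nu,\nu'}y_{p,\nu,\nu'}=1,\qquad y_p(\zeta)\le x_\zeta\ \text{ for all }p,\zeta.$$
By Step 2, its value is at most $C'/q$.

Let $\bar y_p=\sum_{\nu,\nu'}y_{p,\nu,\nu'}$ and $\mathcal H=\sum_{i\le k}1/i$. Since $\sum_p\bar y_p=1$, for some $j\ge1$ there are $j$ requests with $\bar y_p\ge1/(j\mathcal H)$. Keep only these, and set $\bar x_\zeta=\max_p y_p(\zeta)/\bar y_p$. Then $\bar x$ equals $1$ at both roots, is nonincreasing down each tree, and is at most $j\mathcal H x$.

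Round as Garg, Konjevod and Ravi do [8]. Keep both roots, and keep each child $\nu$ of a kept node $\zeta$ independently with probability $\bar x_\nu/\bar x_\zeta$. Each node $\nu$ is kept with probability $\bar x_\nu$, so the expected $\sigma$-cost is at most $j\mathcal HC'/q$.

Fix one of the $j$ requests. Its variables, divided by $\bar y_p$, form a distribution on node pairs. Following [5], let $\xi$ be a median of the in-value. The in-nodes of value at most $\xi$ have total marginal probability at least $1/2$. So do the out-nodes of value at most $-\xi$. Keeping one node from each of these two groups serves the request.

Consider either group. Let $\pi_\nu$ be its positive marginal probabilities and $s\ge1/2$ their sum. Let $s_\zeta\le\bar x_\zeta$ be their sum over the subtree of $\zeta$. Put
$$J=\sum_\nu\pi_\nu\,\mathbf 1[\nu\text{ is kept}]/\bar x_\nu.$$
Then $\mathbb EJ=s$. Two nodes $\nu,\nu'$ with least common ancestor $\zeta$ are both kept with probability $\bar x_\nu\bar x_{\nu'}/\bar x_\zeta$. Hence
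$$\mathbb EJ^2\le\sum_{\zeta:\,s_\zeta>0}s_\zeta^2/\bar x_\zeta\le\sum_\zeta s_\zeta\le(H+2)s.$$
By the Cauchy–Schwarz inequality, $\Pr[J>0]\ge s/(H+2)=\Omega(1)$.

The two trees are rounded independently, so each of the $j$ requests is served with constant probability. Each route has $\delta=O(B)$. We can therefore find a routing of density
$$O(\mathcal HC'/q+B)=O(k^\varepsilon\log2k)\,(C/q+B).\qquad∎$$
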